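\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\fX{\mathfrak{X}}
\def\fY{\mathfrak{Y}}
\def\fd{\mathfrak{d}}
\def\fm{\mathfrak{m}}
\def\fq{\mathfrak{q}}
\def\fs{\mathfrak{s}}
\def\bT{\mathbf{T}}
\def\up{\textstyle\prod_{\mathfrak F}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
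\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{$p$-adic level raising on the eigenvariety for $U(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract}. We prove level raising for finite slope $p$-adic automorphic forms on definite unitary groups $U(n)/\Q$ of any rank, at split and at inert primes $l$. Take a point of the eigenvariety of level prime to $l$ whose Galois representation stays irreducible in the $p$-cyclotomic tower. We show that it lies on a component with prescribed monodromy at $l$ exactly when there is no local obstruction. Nothing is assumed about the residual representation, the weight or the slope. For $U(3)$ we also remove the Eisenstein hypothesis from Zhao's theorem and prove its converse. In place of an Ihara lemma we use patching at a characteristic zero point and a parity argument on a self-dual Hecke module. Finally we construct such intersection points for all odd $n$.

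\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Ribet's level raising theorem \cite{Rib} concerns a weight two eigenform which is not Eisenstein modulo $p$. If its Satake parameter at $l$ becomes degenerate modulo $p$, then the form is congruent to one which is new at $l$. Bella\"iche and Graftieaux \cite{BG} proved a version for $U(3)$ at inert primes.

Newton \cite{New1,New2} found a $p$-adic analogue for definite quaternion algebras, in which the congruence becomes an intersection of two components of an eigenvariety. Zhao \cite{Zha} extended it to $U(3)$ at an inert prime $l$: a point which is not very Eisenstein and satisfies $T_l=l(l^3+1)$ lies on a new component. These proofs rest on an Ihara lemma obtained from strong approximation, and they need the group to have semisimple rank one at $l$. Higher rank, and the existence of such points for $U(3)$, are left open in \cite[\S5.2]{Zha}.

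In higher rank, an Ihara lemma modulo $p$ was conjectured by Clozel, Harris and Taylor \cite{CHT}. Cases at split primes are due to Boyer \cite{Boy} and Yang \cite{Yan}, and level raising congruences also follow from automorphy lifting theorems \cite{BLGGT}. All these results put hypotheses on the residual Galois representation. In this paper we treat the $p$-adic problem in every rank, at both kinds of primes, with no residual hypothesis.

We now fix the notation needed to state the results. Let $E$ be an imaginary quadratic field, $G/\Q$ the unitary group of a definite Hermitian space of dimension $n\geq2$ over $E$, and $p$ an odd prime split in $E$. Let $l\neq p$ be a prime at which $G$ is unramified. Put $q=l$ if $l$ splits and $q=l^2$ if $l$ is inert. Let $\cU_0$ be a level which is hyperspecial at $l$, and let $\cV\subset\cU_0$ be the subgroup which is Iwahori at $l$. The reduced eigenvariety $\cE(\cU_0)$ is a closed subspace of $\cE(\cV)$. A point $x$ has a semisimple representation $\rho_x:G_E\to GL_n(\overline\Q_p)$. Its \emph{Satake parameter} is the multiset of eigenvalues of $q^{(1-n)/2}\rho_x(\mathrm{Frob}_w)$, for a geometric Frobenius at a fixed place $w|l$.

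In higher rank, the distinction between old and new is replaced by a partition $\lambda$ of $n$.

$\bullet$ $\cE(\cV)^\lambda$ is the union of those irreducible components of $\cE(\cV)$ which have a Zariski dense set of classical points whose monodromy operator at $l$ has Jordan type $\lambda$. Thus $\cE(\cV)^{(n)}$ is the Steinberg part.

$\bullet$ $\fX_\lambda$ is the irreducible component, with generic Jordan type $\lambda$, of the space of unipotent $L$-parameters $(\Phi,N)$ at $l$ (section \ref{local}).

$\bullet$ The \emph{string} of length $d$ with \emph{centre} $u$ is $\{uq^{j}:j=\frac{1-d}2,\frac{3-d}2,\dots,\frac{d-1}2\}$, and $j$ is the \emph{position} of $uq^j$. A multiset has \emph{shape} $\lambda$ if it is a sum of strings whose lengths are the parts of $\lambda$. If $l$ is inert we require in addition that, for each $d$, the centres of the strings of length $d$ consist of pairs $u,u^{-1}$ and at most one further centre, equal to $(-1)^{n-d}$.

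\begin{thmA}
Let $x\in\cE(\cU_0)$ be a point such that $\rho_x|_{G_{E(\mu_{p^\infty})}}$ is irreducible, and let $\lambda$ be a partition of $n$. Then $x$ lies on $\cE(\cV)^\lambda$ if and only if its $L$-parameter at $l$ lies on $\fX_\lambda$. If $l$ is split, or if $\rho_x(\mathrm{Frob}_w)$ is semisimple, this holds if and only if the Satake parameter of $x$ has shape $\lambda$.
\end{thmA}

In the situation of \cite{Zha} no hypothesis on the point is needed.

\begin{thmB}
Let $n=3$ and let $l$ be odd and inert. A point $x\in\cE(\cU_0)$ lies on $\cE(\cV)^{new}=\cE(\cV)^{(3)}$ if and only if $T_l(x)=l(l^3+1)$.
\end{thmB}

Theorem B follows from Zhao's theorem by a short dimension count. Theorem A is the main result. It is new also for $U(3)$ at inert primes: a point satisfying its hypothesis with $T_l=-(l^3+1)$ lies on $\cE(\cV)^{(2,1)}$, although this eigenvalue is not expected to give intersections in \cite[\S5.3]{Zha}. For odd $n$, Proposition \ref{exist} produces points to which Theorem A applies with $\lambda=(n)$, for a positive density of split primes and of inert primes. Apart from Theorem B, we do not settle the case where $\rho_x|_{G_{E(\mu_{p^\infty})}}$ is reducible.

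Here is the strategy. Suppose that a self-dual family of multiplicity one crosses a hypersurface where the local representation at $l$ becomes reducible, and meets no new component there. Then duality forces the equation of the hypersurface to vanish to \emph{even} order. On the eigenvariety we do not know this order. After Taylor--Wiles patching, the parameter at $l$ varies freely and the order is \emph{one}. So a new component exists, and it can be cut back down to the eigenvariety.

The patching uses ultraproducts as in Scholze \cite{Sch}. We avoid residual hypotheses by working at a characteristic zero point, following Pan \cite{Pan} and Newton--Thorne \cite{NT}, and our auxiliary primes and the use of resultants are those of Thorne \cite{Tho}. The comparison of a patched eigenvariety with the trianguline variety is due to Breuil, Hellmann and Schraen \cite{BHS1}, under residual hypotheses. Self-duality of patched modules was exploited by Manning \cite{Man} to compute multiplicities. We use the endoscopic classification for unitary groups, in the form (F1) below.

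Section \ref{forms} recalls $p$-adic forms and local parameters. Section \ref{patching} patches at the point $x$. Section \ref{raising} constructs the pairing and raises the level. Section \ref{applications} deduces the theorems and constructs examples.

\section{$p$-adic forms on the definite unitary groups}\label{forms}

\subsection{basic notations}
We take the Hermitian form diagonal, so that $g\mapsto\bar g$ is an automorphism of $G$ over $\Q$. Coefficients lie in a finite extension $L/\Q_p$ with integers $\cO$, which we enlarge when needed. We fix $\overline L\cong\mathbb C$, and $\varepsilon$ is the cyclotomic character. Let $S\ni p,l$ be a finite set of primes outside which $E$ is unramified, the form is unimodular, and the level is the stabilizer of the standard lattice. Put $S'=S\setminus\{p,l\}$. Choose a neat level $\cV'\subset\cV$ which differs from $\cV$ only at $S'$, where it is a product of groups stable under $g\mapsto\bar g$. Let $H'$ be the Hecke algebra of level $\cV'$ at $S'$, and $e_\cV\in H'$ the idempotent of $\cV$. Let $H$ be the Iwahori--Hecke algebra at $l$.

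We use the following facts.

(F1) An automorphic representation $\pi$ of $G$ has an associated semisimple representation $\rho_\pi$ of $G_E$, with $\rho_\pi^c\cong\rho_\pi^\vee\varepsilon^{1-n}$. If $\pi_\infty$ has regular highest weight, then $\pi$ is tempered and has multiplicity one. In that case, at every finite place, the Frobenius semisimple Weil--Deligne representation of $\rho_\pi$ is the base change of the parameter of $\pi_v$, twisted by $|\cdot|^{(1-n)/2}$. See \cite{Mok}, \cite[Theorem 1.7.1]{KMSW} (we need multiplicities only for generic parameters of a pure inner form) and \cite{Car}. The results assumed in \cite{Mok} are supplied by \cite{AGIKMS,HD}.

(F2) The semisimplified parameter of $\pi_v$ is that of its supercuspidal support \cite{Moe}, \cite[\S2]{Pen}.

(F3) For an irreducible smooth representation $\pi_v$ of $G(\Q_v)$, the twist of $\pi_v$ by $g\mapsto\bar g$ is the contragredient \cite{GK}, \cite[Chapter 4]{MVW}.

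Let $\mathcal G_n$ be the group of \cite[\S2.1]{CHT}. If $\rho_x$ is irreducible, the pseudocharacter of the eigenvariety comes near $x$ from a representation $\rho$, which extends to a homomorphism $\tilde\rho$ from $G_\Q$ to $\mathcal G_n$. Its multiplier is $\varepsilon^{1-n}\delta_{E/\Q}^n$, since this is so at classical points \cite{BCsign} and the sign is locally constant. All deformations below have this multiplier.

(F4) For $v\neq p$, the framed deformation ring $R_v$ of $\tilde\rho_x|_{G_{\Q_v}}$ on Artinian $L$-algebras is reduced and equidimensional of dimension $n^2$ \cite[\S3.3]{BeG}.

(F5) The trianguline variety $X_{tri}$ is the Zariski closure of the pairs $(\rho,\delta)$, with $\rho$ a framed $n$-dimensional representation of $G_{\Q_p}$ which is trianguline of regular parameter $\delta$. It is reduced and equidimensional of dimension $n^2+n(n+1)/2$, and these pairs form a dense Zariski open subset \cite[Theorem 2.6]{BHS1}. In particular its germs do not depend on the choice of a basis or lattice. It contains, as a closed subspace, the space of crystalline representations of given regular weights with an ordering of the Frobenius eigenvalues \cite[\S2.2]{BHS2}.

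\subsection{local parameters and the Hecke algebra at $l$}\label{local}
Let $\fX$ be the scheme of pairs $(\Phi,N)$ with $N\in\mathfrak{gl}_n$ and $\Ad(\Phi)N=lN$, where $\Phi$ runs over the $GL_n$-coset of $\mathcal G_n$ which receives an arithmetic Frobenius at $l$ (compare \cite{Hel}). Put $F=q^{(1-n)/2}\Phi^{-1}$ if $l$ splits and $F=q^{(1-n)/2}\Phi^{-2}$ if $l$ is inert. In the inert case $\Phi$ is given by a matrix $g$, and $F=(-1)^{n-1}g^Tg^{-1}$. The Jordan blocks of $N$ divide the eigenvalues of $F$ into strings, which we call the strings of $(\Phi,N)$. A point $x\in\cE(\cU_0)$ with $\rho_x$ irreducible gives a point $(\Phi_x,0)$, and $R_l$ is the completed local ring of $\fX$ there.

The locus $\fX_\lambda^\circ$ where $N$ has type $\lambda$ fibres over the nilpotent orbit, with fibre a coset of the connected centralizer of $N$. So it is smooth and irreducible of dimension $n^2$, and the closures $\fX_\lambda$ are the components of $\fX$. Suppose $d$ occurs $m_d$ times in $\lambda$. An $\mathfrak{sl}_2$-triple identifies the reductive quotient of this coset with the set of tuples $(b_d)\in\prod_dGL_{m_d}$. The centres of the strings of length $d$ are the eigenvalues of $b_d$ in the split case, and of $(-1)^{n-d}b_d^Tb_d^{-1}$ in the inert case. Hence at the generic point of $\fX_\lambda$ the element $\Phi$ is semisimple, and the centres satisfy only the relations in the definition of shape $\lambda$. In particular each eigenvalue has a well defined position there. A tempered point, that is one whose centres have absolute value $1$, is unobstructed. It therefore lies only on the component given by its own Jordan type.

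\begin{lem}\label{shape}
If $(\Phi,0)\in\fX_\lambda$, then the eigenvalues of $F$ have shape $\lambda$. The converse holds if $l$ splits or $F$ is semisimple.
\end{lem}
\begin{proof}
Having shape $\lambda$ is a closed condition, which gives the first claim. Every multiset of shape $\lambda$ comes from some $(\Phi',N)\in\fX_\lambda^\circ$ with $\Phi'$ semisimple, and $(\Phi',0)\in\fX_\lambda$ by scaling $N$. A semisimple $\Phi$ is determined up to conjugacy by the eigenvalues of $F$, so the semisimple case follows. If $l$ splits, the characteristic polynomial map on $GL_n$ is flat. Hence $\Phi$ is a specialization of an element with generic eigenvalues of shape $\lambda$. These are distinct, so that element is semisimple.
\end{proof}

Let $\cA=L[z_1^{\pm1},\dots,z_{n'}^{\pm1}]\subset H$ be the Bernstein subalgebra and $W$ the finite Weyl group, so that $\cA^W$ is the centre of $H$ \cite{Lus}. Characters of $\cA$ will be called \emph{exponents}. In the split case $n'=n$, and the Satake parameter of an exponent is $\{z_i\}$. In the inert case $n'=\lfloor n/2\rfloor$, and it is $\{z_i^{\pm1}\}$, together with $1$ if $n$ is odd. We normalize the $z_i$ so that Casselman's criterion for temperedness gives $|z_1\cdots z_k|\leq1$ for all $k$.

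Let $W_k\subset W$ be the Weyl group of the standard Levi subgroup with first block $GL_k$ and one remaining block. Let $e,e_k\in H$ be the idempotents of the sign characters $T_w\mapsto(-1)^{\ell(w)}$ of the finite Hecke algebras of $W$ and $W_k$. Then $e_ke=e$, the idempotent $e_k$ commutes with $\cA^{W_k}$, and
\[He=\cA e\cong\cA,\qquad e_kHe=\cA^{W_k}e,\qquad eHe=\cA^We.\]
Macdonald's formula \cite{Mac}, transported by the Iwahori--Matsumoto involution, gives a constant $C\neq0$ such that
\begin{equation}\label{mac}
eae=C\sum_{w\in W/W_k}w(a\,c_k)\,e\qquad(a\in\cA^{W_k}).
\end{equation}
Here, with $\eta=(-1)^n$,
\begin{equation}\label{cfun}
c_k=\prod_{i\leq k}\prod_{u}\frac{z_i-qu}{z_i-u}\cdot\Bigg[\prod_{i<j\leq k}\frac{z_iz_j-q}{z_iz_j-1}\prod_{i\leq k}\frac{z_i-\eta l}{z_i-\eta}\Bigg].
\end{equation}
The bracket occurs only in the inert case. The variable $u$ runs over the Satake parameter with $z_1,\dots,z_k$ removed, and in the inert case with their inverses removed too.

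A module of finite length is \emph{multiplicity free} if its Jordan--H\"older factors over an algebraic closure are distinct. Every simple $H$-module with central character $Ws$ is a factor of the fibre of $He$ at $Ws$, because $He$ has the same character as the universal principal series. So for a multiplicity free module $V$ with this central character,
\begin{equation}\label{rank}
\dim eV\leq1,\qquad\text{and}\qquad\dim e_kV_{W_ks}\leq1\quad\text{if }\mathrm{Stab}_W(s)\subset W_k.
\end{equation}
Here $V_{W_ks}$ is the generalized eigenspace for $\cA^{W_k}$. The second bound holds because $\cA^{W_k}$ is then \'etale over $\cA^W$ at $W_ks$.

\subsection{overconvergent forms}\label{over}
We use distributions, and a level at $p$ which is stable under transposition. Fix a closed polydisc $X$ in the weight space containing an algebraic weight and the weight of the point under study. Let $\kappa$ be its universal character, extended to the diagonal torus of $GL_n(\Q_p)$ trivially on matrices with $p$-power entries. Extend it to the big cell by $\kappa(ut\bar u)=\kappa(t)$, for $u$ upper and $\bar u$ lower unipotent. For $m$ large in terms of $X$, put
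\[J=\{g\in GL_n(\Z_p):g_{ij}\in p^{(m+1)|i-j|}\Z_p\}.\]
Let $\mathcal N$ be the polydisc of upper unipotent matrices with coordinates $p^{-m(j-i)}u_{ij}$. Give this coordinate \emph{height} $j-i$. Let $D$ be the Banach $\cO(X)$-module of distributions on $\mathcal N$ with orthonormal basis dual to the monomials. Let $D^{\geq h}$ be the part which kills the polynomials of height $<h$.

The monoid generated by $J$ and the diagonal matrices contracting $\mathcal N$ acts on the functions on $\mathcal N$ by $(fg)(u)=\kappa(t')f(u')$, where $gu=u't'\bar u'$. Modulo $p$, an element of $J$ just rescales the monomials. It follows that the dual action preserves $D$ and its unit ball $D^\circ$, and is smooth on $D^\circ/p^j$. For a $J$-module $A$ put
\[\cF(\cV',A)=\{f:G(\Q)\backslash G(\A_f)\to A\ :\ f(gu)=u_p^{-1}f(g)\text{ for }u\in\cV'^pJ\}.\]
The matrix $\mathrm{diag}(p^{n-1},\dots,p,1)$ multiplies a basis vector of height $h$ by $p^h$. So its Hecke operator $U_p$ is compact, and
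\begin{equation}\label{slope}
\|U_pf\|\leq p^{-h}\|f\|\quad\text{if $f$ has values in a closed $J$-stable submodule of }D^{\geq h}.
\end{equation}

The function $\kappa(u_2^Tu_1)$ is analytic on $\mathcal N\times\mathcal N$. It defines a pairing $\beta$ on $D$ with $\beta(g\mu,\mu')=\beta(\mu,g^T\mu')$, for which different heights are orthogonal. At a dominant algebraic weight, the functions $\kappa(u_2^T\,\cdot\,)$ span the algebraic induction of $\kappa$. So the quotient of $D_\kappa$ by $\ker\beta$ is an irreducible algebraic representation $V_\kappa$. The algebraic induction contains all polynomials of height $<h$ once $\kappa$ is regular enough, and then $\ker\beta\subset D_\kappa^{\geq h}$. Therefore the determinant $d_h\in\cO(X)$ of $\beta$ in heights $<h$ is nonzero. By Cramer's rule, over any quotient of $\cO(X)$,
\begin{equation}\label{shap}
d_h\cdot\ker\beta\subset D^{\geq h}.
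\end{equation}

\subsection{eigenvarieties and classical points}
The eigenvariety machine \cite{Buz,Che1}, applied to $\cF(\cV',D)$, gives a space $\cE\to X$ with a coherent sheaf $\cM$ of $H\otimes H'$-modules. Locally $\cM$ is finite projective over an affinoid of $X$. The reduced eigenvariety is determined by its classical points \cite[Proposition 7.2.8]{BC}. So over $X$ the spaces $\cE(\cV)$ and $\cE(\cU_0)$ are the supports of $e_\cV\cM$ and $e_\cV e_{sph}\cM$, where $e_{sph}\in H$ is the hyperspecial idempotent. Spherical Hecke operators at any prime are polynomials in the pseudocharacter, so we need only use those at split primes outside $S$. The weight and the operators at $p$ define a character $\delta$ of the diagonal torus, which at classical points is the parameter attached to the refinement.

Let $\cE^{irr}$ be the Zariski open locus where $\rho_y$ is irreducible. Call $y\in\cE^{irr}$ \emph{good} if its weight $\kappa$ is algebraic and so regular, compared with its slopes, that the following two conditions hold. First, $\ker\beta\subset D_\kappa^{\geq h}$ for some $h$ greater than the slope of $U_p$. Second, the Frobenius eigenvalues prescribed by $\delta$ have valuations differing by more than $1$. By \eqref{slope}, the $y$-part of the fibre of $\cM$ at $\kappa$ then consists of classical forms, and these are unramified at $p$. By the usual argument \cite[\S6.4]{Che1}, good points are Zariski dense in $\cE^{irr}$. Moreover a good point has a basis of neighbourhoods, finite over affinoids of $X$, in which the fibres over a Zariski dense set of weights consist of good points.

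\begin{lem}\label{multone}
Let $x\in\cE^{irr}$ have weight $\kappa$. Some element of $\widehat\cO_{\cE,x}\otimes H\otimes H'$ acts on the free $\widehat\cO_{X,\kappa}$-module $\widehat\cM_x$ with a characteristic polynomial of nonzero discriminant.
\end{lem}
\begin{proof}
A finite dimensional module is multiplicity free exactly when some element of the algebra acts on it with distinct eigenvalues. Consider the set of $y\in\cE$ such that the $y$-part of the fibre of $\cM$ at its weight is a multiplicity free $H\otimes H'$-module. It is Zariski open, since \'etale locally on $X$ this part lifts to a direct summand. It contains the good points by (F1). So it contains the generic point of each branch at $x$, which is the assertion.
\end{proof}

\section{Patching at a point}\label{patching}

In sections \ref{patching} and \ref{raising}, $x$ is as in Theorem A. We write $\kappa_x$ for its weight and $\ad$ for the adjoint representation of $\tilde\rho_x$ on $\mathfrak{gl}_n$.

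\begin{thm}\label{patch}
There exist
\begin{itemize}
\item a power series ring $S_\infty$ over $\widehat\cO_{X,\kappa_x}$, with augmentation ideal $\mathfrak a$;
\item a finite free $S_\infty$-module $M$ with an action of $H\otimes H'$, and a commutative $S_\infty$-algebra $\bT\subset\End_{S_\infty}(M)$ commuting with this action;
\item a reduced equidimensional complete local $\widehat\cO_{X,\kappa_x}$-algebra $R'$, and a surjection $R=R_l\widehat\otimes_LR'\to\bT$ of $\widehat\cO_{X,\kappa_x}$-algebras,
\end{itemize}
with the following properties.

(1) $M/\mathfrak aM=\widehat\cM_x$, compatibly with $H\otimes H'$ and with the $L$-parameter at $l$.

(2) $\dim R=\dim S_\infty$.

(3) The centre of $H$ acts through $R_l$, by the eigenvalues of $F$. The centre of $H'$ acts by operators which are integral over $R'$.
\end{thm}

\subsection{auxiliary primes}
For $\sigma\in G_E$ and an eigenvalue $\alpha$ of $\rho_x(\sigma)$, let $\mathrm{pr}_{\sigma,\alpha}$ be the projector onto the generalized eigenspace.

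\begin{lem}\label{sigma}
There are $\sigma_1,\dots,\sigma_r\in G_{E(\mu_{p^\infty})}$ and projectors $\mathrm{pr}_i=\mathrm{pr}_{\sigma_i,\alpha_i}$ such that the map $c\mapsto(\tr(\mathrm{pr}_i\,c(\sigma_i)))_i$ is injective on $H^1(G_{\Q,S},\ad(1))$.
\end{lem}
\begin{proof}
The constituents of $\rho_x$ on an open normal subgroup of $G_E$ are conjugate. If $\tau$ and $\tau(1)$ were both constituents, we would get $\tau\cong\tau(j)$ for some $j>0$, which is impossible on determinants. So $\ad(1)$ has no invariants under any open subgroup. Let $K_\infty$ be the field cut out by $\tilde\rho_x$ and $\varepsilon$. The Lie algebra of $\mathrm{Gal}(K_\infty/\Q)$ is reductive, and acts on $\ad(1)$ semisimply and without invariants. So its cohomology vanishes, and $H^1(K_\infty/\Q,\ad(1))=0$ by Lazard's comparison theorem.

Thus for a nonzero class $c$ there is $\gamma\in G_{K_\infty}$ with $c(\gamma)\neq0$. The group $\rho_x(G_{E(\mu_{p^\infty})})$ is irreducible. Its Zariski closure is therefore reductive, so its semisimple elements are Zariski dense in it and span the matrix algebra. Hence $\tr(\mathrm{pr}_{\sigma,\alpha}c(\gamma))\neq0$ for some $\sigma\in G_{E(\mu_{p^\infty})}$ and some $\alpha$. Since $c(\gamma\sigma)=c(\gamma)+c(\sigma)$, one of $\sigma$ and $\gamma\sigma$ detects $c$. We conclude by induction on the dimension of the kernel.
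\end{proof}

For $\nu\geq1$ choose a set $Q_\nu$ of $r$ primes $v_{i,\nu}\notin S$, split in $E$ and congruent to $1$ modulo $p^\nu$, with geometric Frobenius elements tending to $\sigma_i$ in $G_{\Q,S}$. Fix a nonprincipal ultrafilter $\mathfrak F$ on the set of $\nu$. We write $\up$ for ultraproducts, and ``almost all'' refers to $\mathfrak F$.

Let $K\supset E(\mu_p)$ be a finite Galois extension of $\Q$, unramified outside $S$, which trivializes the semisimple reduction $\bar\rho_x$. Let $\Gamma_\nu$ be the Galois group over $\Q$ of the maximal pro-$p$ extension of $K$ unramified outside $S\cup Q_\nu$. By class field theory its number of topological generators is bounded. So the quotient $\Gamma_{\nu,j}$ by the intersection of the open normal subgroups of index $\leq j$ has bounded order. Put $\Gamma_\infty=\varprojlim_j\up\Gamma_{\nu,j}$. Each finite continuous quotient of $\Gamma_\infty$ is a quotient of almost all $\Gamma_\nu$. The group $\Gamma_\infty$ acts on $\ad$, has a subgroup $\Gamma_{\infty,E}$ of index two, and receives $G_{\Q_v}$ for $v\in S$. The Frobenius elements and generators of tame inertia at the $v_{i,\nu}$ give elements $\phi_i,\tau_i\in\Gamma_{\infty,E}$, with $\rho_x(\phi_i)=\rho_x(\sigma_i)$ and $\rho_x(\tau_i)=1$.

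\begin{lem}\label{selmer}
Let $\mathrm{Sel}\subset H^1(\Gamma_\infty,\ad)$ consist of the classes $c$ which are trivial at all $v\in S$ and satisfy $c(\tau_i)\in L\,\mathrm{pr}_i$ for all $i$. Then
\[\dim\mathrm{Sel}+\sum_{v\in S}h^0(\Q_v,\ad)\leq r-n(n-1)/2.\]
\end{lem}
\begin{proof}
Fix a stable lattice $\ad^\circ$, and a generator $\mathrm{pr}_i^\circ$ of $\ad^\circ\cap L\,\mathrm{pr}_i$. Define $\mathrm{Sel}_{\nu,j}\subset H^1(G_{\Q,S\cup Q_\nu},\ad^\circ/p^j)$ by the same conditions, using multiples of $\mathrm{pr}_i^\circ$. Let $\nu$ be large in terms of $j$. The local condition at $v=v_{i,\nu}$ has order $|H^0(\Q_v,\ad^\circ/p^j)|\cdot|\cO/p^j|$. Its annihilator consists of the unramified classes whose value at Frobenius is orthogonal to $\mathrm{pr}_i^\circ$. So the dual Selmer group is the kernel of the map of Lemma \ref{sigma} with coefficients in $(\ad^\circ)^\vee(1)/p^j$. Its order is bounded independently of $j$, since the cohomology of $G_{\Q,S}$ with coefficients in a lattice is finitely generated.

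The invariants of complex conjugation on $\ad$ have dimension $n(n-1)/2$. The Greenberg--Wiles formula now gives
\[|\mathrm{Sel}_{\nu,j}|\ll|\cO/p^j|^{\,r-n(n-1)/2-\sum_{v\in S}h^0(\Q_v,\ad)},\]
uniformly in $j$. On the other hand, take a basis of $\mathrm{Sel}$, scaled so that the cocycles and the local conditions are integral. Modulo $p^j$ it generates a group of order $\gg|\cO/p^j|^{\dim\mathrm{Sel}}$. This group comes from a finite quotient of $\Gamma_\infty$, so it embeds in $\mathrm{Sel}_{\nu,j}$ for almost all $\nu$. Let $j$ tend to infinity.
\end{proof}

\subsection{patched overconvergent forms}
Let $n_i$ be the rank of $\mathrm{pr}_i$. At $v=v_{i,\nu}$ take the standard parahoric subgroup of type $(n_i,n-n_i)$. The determinant of its first block maps it onto $\mathbb F_v^\times$, and then onto $\Z/p^\nu$, in such a way that the chosen generator of tame inertia corresponds to $1$. Let $\cV_\nu\subset\cV'$ be the level defined by the kernels. The Hecke algebra of the Levi subgroup acts on forms of this level, compatibly with the Jacquet module \cite[\S3]{Tho}. It provides a diamond operator $1+t_i$, and the Hecke polynomials $P_i,P_i'$ of the two blocks, of degrees $n_i$ and $n-n_i$. Put $\Res=\prod_i\Res(P_i,P_i')$, a product of resultants. We choose the square roots of the $v_{i,\nu}$ tending to $1$.

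Let $\Lambda^\circ=\cO[t_1,\dots,t_r]/(t_1^a,\dots,t_r^a)$ for some $a\geq1$, and $\Lambda=\Lambda^\circ[1/p]$. For a finite smooth $\cO[J]$-module $A$ put
\[\cF_\Lambda(A)=\up\big(\cF(\cV_\nu,A)\otimes_{\cO[[t]]}\Lambda^\circ\big).\]
By neatness the diamond operators act freely on the double cosets. A choice of representatives thus gives $\cF_\Lambda(A)=A\otimes V_\Lambda^\circ$, where $V_\Lambda^\circ=\varprojlim_j\up(\Lambda^\circ/p^j)^{h_\nu}$ for some integers $h_\nu$. This is the completion of a free $\Lambda^\circ$-module, possibly of infinite rank. Take the union over the finite submodules of $D^\circ/p^j$, then the limit over $j$, and invert $p$. We obtain an orthonormalizable $\cO(X)\otimes\Lambda$-module
\[B_\Lambda=D\widehat\otimes V_\Lambda,\qquad V_\Lambda=V_\Lambda^\circ[1/p].\]
The same construction with $V_\kappa$ in place of $D$ gives \emph{patched classical forms}. All the Hecke operators above act on $B_\Lambda$, and \eqref{slope} still holds.

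From now on we keep only the direct summands with residual representation $\bar\rho_x$. Let $\bT_\nu$ be the corresponding local factor of the completed Hecke algebra of tame level $\cV_\nu^p$. Then $\up\bT_\nu$ acts on $B_\Lambda$ with norm at most $1$. Each $\bT_\nu$ is generated by a determinant deforming $\bar\rho_x$, and this determinant factors through $\Gamma_\nu$. As the number of generators is bounded, the $\bT_\nu$ are quotients of one complete Noetherian local ring \cite[\S3]{Che2}. Let $\fm$ be its maximal ideal. We get a continuous pseudocharacter of $\Gamma_{\infty,E}$ with values in $\varprojlim_j\up\bT_\nu/\fm^j$. Any homomorphism with bounded image from $\up\bT_\nu$ to an affinoid algebra factors continuously through this ring, because the finitely many generators of $\fm$ go to topologically nilpotent elements.

\begin{lem}\label{control}
A power of $\Res\cdot U_p$ is compact on $B_\Lambda$. Let $\cE_\Lambda$ and $\cM_\Lambda$ be the resulting eigenvariety and sheaf. Then $\cM_\Lambda$ is locally finite projective over $\cO(X')\otimes\Lambda$ for affinoids $X'\subset X$. The sheaf $\cM_\Lambda/(t)=\cM_L$ is the pullback of $\cM$ to the \'etale $\cE$-space which classifies coprime factorizations, of degrees $(n_i,n-n_i)$, of the characteristic polynomials of the $\sigma_i$.
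\end{lem}
\begin{proof}
The indices $i$ are treated independently, so we write the proof for $r=1$. First let $\Lambda=L$. Let $B^I$ be the module patched at Iwahori level at $v_{1,\nu}$. Since $v_{1,\nu}\to1$, the Iwahori--Hecke algebras act on it through the group algebra of $\Z^n\rtimes\mathfrak S_n$. Put $\mathfrak S'=\mathfrak S_{n_1}\times\mathfrak S_{n-n_1}$ and $\mathcal C=L[\Z^n]=L[Y_1^{\pm1},\dots,Y_n^{\pm1}]$. Then $B_L=(B^I)^{\mathfrak S'}$, while $B=(B^I)^{\mathfrak S_n}$ is the unpatched module of level $\cV'$. Write
\[\prod_{i\leq n_1<j}(Y_i\otimes1-1\otimes Y_j)=\sum_ka_k\otimes b_k,\qquad a_k,b_k\in\mathcal C^{\mathfrak S'}.\]
The sum $\sum_ka_kw(b_k)$ equals $\Res$ for $w\in\mathfrak S'$, and $0$ for other $w\in\mathfrak S_n$. Consider the multiplication map $\mathcal C^{\mathfrak S'}\otimes_{\mathcal C^{\mathfrak S_n}}B\to B_L$, and the map
\[f\longmapsto\sum_ka_k\otimes\sum_{w\in\mathfrak S_n/\mathfrak S'}w(b_kf)\]
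in the other direction. Both composites are multiplication by $\Res$. Both maps commute with $U_p$, which is compact on $B$. The ring $\mathcal C^{\mathfrak S_n}$ acts on $B$ through the characteristic polynomial of $\sigma_1$. This proves the lemma for $\Lambda=L$.

In general $B_\Lambda$ has a finite Hecke stable filtration, split over $\cO(X)$, with graded pieces $B_L$. So $\Res\cdot U_p$ is triangular with compact diagonal, and a power of it is compact. The rest is Riesz theory.
\end{proof}

\subsection{local-global compatibility}

\begin{lem}\label{lgc}
Let $y\in\cE_\Lambda$ lie over $\cE^{irr}$. Let $\rho:\Gamma_{\infty,E}\to GL_n(\cO_{\cE_\Lambda,y})$ be the representation given by the pseudocharacter.

(a) The centre of $H$ acts through the normalized Frobenius eigenvalues of $\rho$ at $l$. Each central element of $H'$ satisfies a monic equation whose coefficients are polynomials in traces of $\rho$ on decomposition groups above $S'$.

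(b) The characteristic polynomial of $\rho(\phi_i)$ is $P_iP_i'$. The element $\rho(\tau_i)$ acts by $1+t_i$ on $\ker P_i(\rho(\phi_i))$, and trivially on $\ker P_i'(\rho(\phi_i))$.

(c) The pair $(\rho|_{G_{\Q_p}},\delta)$ defines a map from the germ of $\cE_\Lambda$ at $y$ to $X_{tri}$.
\end{lem}
\begin{proof}
Each assertion says that a coherent subsheaf of $\cM_\Lambda$ vanishes over $\cE^{irr}$. Since $\cM_\Lambda$ is torsion free over $X$, the support of such a subsheaf is a union of irreducible components. So it is enough to work near good points. There, by projectivity, it is enough to work on the fibres over a dense set of weights. Thus let $y$ be good of weight $\kappa$. Let $M_y$ be the $y$-part of the fibre of $\cM_\Lambda$ at $\kappa$, and let $A$ be the Artinian ring through which $\cO_{\cE_\Lambda,y}$ acts on it. By \eqref{slope}, $M_y$ embeds in the patched classical forms of weight $\kappa$. Hence identities between Hecke operators and traces which hold on classical forms for all $\nu$ hold on $M_y$.

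(a) The first identity follows from (F1) and (F2). For $v\in S'$, only finitely many Bernstein components have $\cV'_v$-fixed vectors. On each, the centre acts by regular functions of an unramified twist of the supercuspidal support. By (F2) the coordinates of this twist, and their inverses, are integral over the ring generated by the traces of the powers of a Frobenius element. This gives equations which do not depend on $\nu$ or $\kappa$.

(b) Let $v=v_{i,\nu}$, and let $\pi_v$ be a local component contributing to level $\cV_\nu$. Put
\[\varrho=\prod(\alpha-\alpha')(\alpha-v\alpha')(v\alpha-\alpha'),\]
the product being over the roots $\alpha$ of $P_i$ and $\alpha'$ of $P_i'$. Consider a generalized eigenspace for $P_i,P_i',t_i$ in the invariants of $\pi_v$. It has dimension at most $n!$, so if $\varrho$ has eigenvalue zero it is killed by $\varrho^{n!}$. Otherwise the two supercuspidal supports are disjoint and unlinked. Then $\pi_v$ is irreducibly induced from $\psi\pi_1\otimes\pi_2$, with $\pi_1,\pi_2$ unramified and $\psi$ the diamond character, and the eigenspace is a line. By (F1), the identities
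\begin{gather*}
\det(Y-\rho(\phi_i))=P_iP_i',\\
(\rho(\tau_i)-1-t_i)P_i'(\rho(\phi_i))=0,\qquad(\rho(\tau_i)-1)P_i(\rho(\phi_i))=0
\end{gather*}
therefore hold on classical forms after multiplication by $\varrho^{n!}$. We read the last two as trace identities, by pairing with arbitrary group elements. In the limit $\varrho$ becomes $\Res(P_i,P_i')^3$, which is a unit of $A$.

(c) A power of $U_p$ carries classical forms of level $J$ to forms whose level at $p$ is a conjugate of the Iwahori subgroup. So $M_y$ embeds in the patched classical forms of that level. Let $P_p$ be the Hecke polynomial at $p$, whose coefficients are central in the Iwahori--Hecke algebra. We multiply it by a fixed power of $p$ to make it integral. On $M_y$ it is a constant times $\prod_j(Y-\varphi_j)$, where the $\varphi_j\in A$ are the eigenvalues prescribed by $\delta$.

Let $\bT_\nu^\kappa$ be the reduced algebra generated by $\bT_\nu$ and the coefficients of $P_p$, acting on classical forms. Let $\cL_\nu$ be the image of $\bT_\nu^\kappa[G_E]$ in $\prod_\pi\End(\rho_\pi)$. By (F1) it is a lattice in a semistable representation of $G_{\Q_p}$, with weights independent of $\nu$, and $P_p(\varphi)$ kills its $D_{st}$. Let $A^\circ$ be the image of $\up\bT_\nu^\kappa$ in $A$, and $\cL$ the image of $A^\circ[\Gamma_{\infty,E}]$ in $M_n(A)$. Both are finite over $\Z_p$.

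The $\bT_\nu^\kappa$ are quotients of one Noetherian ring. So the map to the finite ring $A^\circ/p^j$ comes from $\bT_\nu^\kappa$ for almost all $\nu$, compatibly with traces. An element of the group algebra which vanishes in $\cL_\nu$ is orthogonal to the group under the trace form. The map $z\mapsto(\tr z\rho(\gamma))_\gamma$ is injective on $\cL$. Hence the image of that element in $\cL/p^j$ is divisible by $p^{j-c}$, with $c$ independent of $j$. It follows that for each $j$ the module $\cL/p^j$ is a quotient of some $\cL_\nu$, compatibly with $G_{\Q_p}$ and $P_p$.

We now use two results of Liu \cite{Liu}. By his main theorem, a lattice is semistable if all its reductions are subquotients of semistable lattices with weights in a fixed range. So $\cL[1/p]$ is semistable. By \cite[Theorem 2.4.2]{Liu}, two torsion Kisin modules of bounded height with the same \'etale $\varphi$-module contain $p^{c'}$ times each other, for a uniform $c'$. After a Tate twist, apply this to $\mathfrak M(\cL)/p^j$ and to the image $\mathfrak N$ of $\mathfrak M(\cL_\nu)$, where $\mathfrak M$ is the covariant Kisin module. Recall that $(\mathfrak M/u\mathfrak M)[1/p]=D_{st}$. So $P_p(\varphi)\mathfrak N\subset u\mathfrak N$, and $p^{2c'}P_p(\varphi)$ kills $\mathfrak M(\cL)/(p^j,u)$ for every $j$.

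Thus $\rho$ is semistable over $A$ and $P_p(\varphi)=0$ on its $D_{st}$. The $\varphi_j$ are residually distinct, with no ratio equal to $p$. So $\rho$ is crystalline with eigenvalues $\varphi_j$, and (F5) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{patch}]
The eigenvalues $\alpha_i$ define a point of $\cE_\Lambda$ above $x$. Let $M_0$ be the inverse limit over $\Lambda$ of the completed stalks of $\cM_\Lambda$ at this point. By Lemma \ref{control}, $M_0$ is finite free over $S_0=\widehat\cO_{X,\kappa_x}[[t_1,\dots,t_r]]$, and $M_0/(t)=\widehat\cM_x$. Let $\bT_0\subset\End_{S_0}(M_0)$ be the local $S_0$-algebra generated by $\up\bT_\nu$, the operators at $p$ and the coefficients of the $P_i,P_i'$. It carries a deformation $\tilde\rho:\Gamma_\infty\to\mathcal G_n(\bT_0)$ of $\tilde\rho_x$. By Lemma \ref{lgc}(b) and Hensel's lemma, $\bT_0$ is topologically generated by the traces and the values of $\delta$.

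For each $v\in S$ adjoin $n^2$ formal variables, the entries of a matrix $Y_v$. This turns $S_0,\bT_0,M_0$ into $S_\infty,\bT,M$. By Lemma \ref{lgc}(c), the conjugates of the $\tilde\rho|_{G_{\Q_v}}$ by $1+Y_v$ define a map
\[R^{loc}=R_l\ \widehat\otimes\ \widehat{\textstyle\bigotimes}_{v\in S'}R_v\ \widehat\otimes\ \widehat\cO_{X_{tri},(\rho_x,\delta_x)}\longrightarrow\bT.\]
A relative tangent vector is constant on $\delta$. So it is determined by its class in $H^1(\Gamma_\infty,\ad)$ and by the values of the $Y_v$, which trivialize this class at each $v\in S$. The class lies in $\mathrm{Sel}$, by Lemma \ref{lgc}(b). By Lemma \ref{selmer}, $\bT$ is a quotient of a power series ring $R=R_l\widehat\otimes R'$ over $R^{loc}$ in $r-n(n-1)/2$ variables. By (F4) and (F5) this ring is reduced and equidimensional, of dimension
\[n^2|S|+\frac{n(n+1)}2+r-\frac{n(n-1)}2=n^2|S|+n+r=\dim S_\infty.\]
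Property (3) is Lemma \ref{lgc}(a).
\end{proof}

Since $M$ is free over $S_\infty$, all its associated primes are minimal primes of the reduced ring $R$. So $\bT$ is reduced, and $\Spec\bT$ is a union of components of $\Spec R$. The element of Lemma \ref{multone} lifts to $\bT\otimes H\otimes H'$, and its discriminant remains nonzero. So \emph{$M_\fq$ is a multiplicity free $H\otimes H'$-module for every minimal prime $\fq$ of $R$}.

\begin{lem}\label{special}
Let $\fq$ be a minimal prime of $R$ lying over $\fX_\mu$.

(1) If $f\in H\otimes H'$ is an idempotent with $fM_\fq\neq0$, then the support of $f\cM$ has a component through $x$ whose good points have monodromy of type $\mu$.

(2) For every exponent $(z_i)$ of $M_\fq$ and every $k$, the positions of $z_1,\dots,z_k$ have sum $\leq0$.
\end{lem}
\begin{proof}
(1) The ring $\bT/\fq$ contains $S_\infty$ and is finite over it, so it has a prime above $\mathfrak a$. This prime is a generic point of the support of $f\widehat\cM_x$. Thus a branch at $x$ has its $L$-parameter in $\fX_\mu$. This is a Zariski closed condition on $\cE^{irr}$, so it holds at all good points of the corresponding component. These are tempered, so they have type $\mu$.

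(2) Argue in the same way with the image of $\bT\otimes\cA$, and with the support of $\cM$ in $\cE\times\Spec\cA$. We find a tempered representation, of monodromy type $\mu$, with an exponent obtained from $(z_i)$ by giving complex values to the centres. Compute $\sum(\log_q|z|)^2$ over its Satake parameter. By temperedness this is the sum of the squares of the positions in strings of lengths $\mu$. Using the specialized strings, it is the same sum plus $\sum d(\log_q|u|)^2$, where $d$ and $u$ run over their lengths and centres. So all $|u|=1$, and the claim is Casselman's criterion.
\end{proof}

\section{$p$-adic level raising}\label{raising}

\subsection{A natural pairing}

\begin{prop}\label{pairing}
There is an $S_\infty$-bilinear pairing $M\times M\to S_\infty$ which becomes perfect after inverting a nonzero element of $\cO(X)$. The elements of $\bT$ and $\cA$ are self-adjoint for it, and so are $e$ and the $e_k$. The adjoint of $h\in H'$ is its image $h^\dagger$ under $g\mapsto\bar g^{-1}$.
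\end{prop}
\begin{proof}
Choose $\gamma\in G(\A_f)$, trivial away from $p$, $l$ and $Q_\nu$, such that $g^\dagger=\gamma^{-1}\bar g^{-1}\gamma$ has the following form.

$\bullet$ At $p$ it is transposition.

$\bullet$ At a prime of $Q_\nu$ it is transposition, followed by the diagonal conjugation which restores the parahoric subgroup.

$\bullet$ At a split $l$ it is $w_0g^Tw_0$, where $w_0$ is the longest element of $W$. At an inert $l$ it is the inverse of entrywise conjugation in a Witt basis adapted to the Iwahori subgroup.

Then $\dagger$ preserves the level. On $\cF(\cV_\nu,D)$ put
\[(f,f')=\sum_{g\in G(\Q)\backslash G(\A_f)/\cV_\nu^pJ}\beta\big(f(g),f'(\bar g\gamma)\big).\]
A change of variables shows that the adjoint of the double coset of $g$ is that of $g^\dagger$. The operators at $p$, at $Q_\nu$ and at the split primes outside $S$ come from double cosets of diagonal matrices, so they are self-adjoint. In particular $\sum_d(df,f')d^{-1}$, summed over the group of diamond operators, is bilinear over the group ring. These pairings patch to a pairing on $B_\Lambda$. Use representatives $g$ in the first variable and $\bar g\gamma$ in the second. Then the patched pairing is the tensor product of $\beta$ with the standard nondegenerate pairing on $V_\Lambda$. It induces pairings on $M_0$ and $M$.

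Choose $h$ greater than the slope of $x$. Let $\bar S$ be the quotient of the power series ring $S_0$ by the $a$-th powers of all its variables, including those of weight space. Then $M_0\otimes\bar S$ is a direct summand of $B_\Lambda\otimes\bar S$. It is an orthogonal summand, since its projector is a limit of polynomials in commuting self-adjoint operators. So an element of its radical is orthogonal to all of $B_\Lambda\otimes\bar S$, and hence has values in $\ker\beta$. By \eqref{shap} and \eqref{slope}, $U_p$ has only slopes $\geq h$ on $d_h$ times the radical. Thus $d_h$ kills the radical. As $\bar S$ is Artinian and Gorenstein, $d_h$ also kills the cokernel of the map from $M_0\otimes\bar S$ to its dual. This holds for all $a$, so the pairing on $M$ is perfect after inverting $d_h$.

At $l$, the map $\dagger$ sends $T_s$ to $T_{w_0sw_0}$ for a finite simple reflection $s$, and $T_\xi$ to $T_{w_0(\xi)}$ for a dominant translation $\xi$. By the braid relations, it agrees on these elements with conjugation by $T=T_{w_0}^{\pm1}$, for one choice of sign. Replace the pairing by $(f,Tf')$. Then all $T_s$ and $T_\xi$ are self-adjoint, and hence so are $\cA$, $e$ and the $e_k$.
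\end{proof}

\subsection{some duality results}\label{duality}
Fix $\lambda$ with $(\Phi_x,0)\in\fX_\lambda$. We first remove the primes other than $l$ from the picture, and then pass to a model of $\fX$ which is a cone.

Since $x\in\cE(\cU_0)$, the module $e_\cV e_{sph}M$ is nonzero. Let $\fq_0$ be a minimal prime of $R$ in its support. It lies over $\fX_{(1^n)}$, by Lemma \ref{special}(1). Let $K'$ be a large finite extension of the field $R'_{\fq_0\cap R'}$. Nonzero elements of $\cO(X)$ are invertible in $K'$. Put $\omega=\Hom_{S_\infty}(\bT,S_\infty)$, a torsion free $\bT$-module of generic rank one. By Proposition \ref{pairing}, the map $M\to\Hom_{\bT}(M,\omega)$ becomes an isomorphism after applying $\otimes_{R'}K'$.

By Bernstein's theorem, $H'$ is finite over its centre, which is finitely generated. So by Theorem \ref{patch}(3), $H'\otimes K'$ acts on $M\otimes_{R'}K'$ through a finite dimensional $K'$-algebra, which we may assume split. Write $e_\cV$ as a sum of orthogonal primitive idempotents of this algebra. For one of them, say $f$, the module $M'=f(M\otimes_{R'}K')$ has $e_{sph}M'\neq0$ generically over $\fX_{(1^n)}$. The generic principal series is irreducible, so the same holds for $eM'$. By (F3), each simple module of the algebra is isomorphic to its dual twisted by $\dagger$. Therefore $f^\dagger=bfb^{-1}$ for a unit $b$, and $(m,bm')$ is a perfect $\omega$-valued pairing on $M'$.

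Let $(\Phi,N_\lambda)$ be a generic point of $\fX_\lambda$, defined over a large finitely generated field $\Omega\supset L$. Then $\Phi$ is semisimple, and $(\Phi,0)$ specializes to $(\Phi_x,0)$. The morphism $\Spec(R\otimes_{R'}K')\to\fX$ is regular. Indeed, by Noether normalization of $R'$, its source is \'etale over a localization of a power series ring over $R_l$. Its image contains $(\Phi_x,0)$, and hence also $(\Phi,0)$. The preimage of the smooth component $\fX_{(1^n)}$ is irreducible.

Let $\mathfrak z$ and $\mathfrak v$ be the eigenspaces of $\Ad\Phi$ on $\mathfrak{gl}_n$ for the eigenvalues $1$ and $l$, and put
\[\fY=\{(z,N)\in\mathfrak z\times\mathfrak v:[z,N]=0\}.\]
Since $\Phi$ is semisimple, the map $(g,z,N)\mapsto g(\Phi\exp z,N)g^{-1}$ is formally smooth, from the completion of $GL_n\times\fY$ at $(1,0,0)$ to that of $\fX$ at $(\Phi,0)$. The connected centralizer of $\Phi$ has finitely many orbits $O$ on $\mathfrak v$. The locus $\fY_O^\circ$ where $N\in O$ is a vector bundle over $O$, of total dimension $\dim\mathfrak z$. So the closures $\fY_O$ are the components of $\fY$. They are cones, and therefore stay irreducible after completion at the origin.

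Now extend scalars from $L$ to $\Omega$, and complete $R\otimes_{R'}K'$ at a point above $(\Phi,0)$. Then pull back along the formally smooth map above, and pass to an algebraic closure of the residue field. All these operations are flat. We obtain a reduced ring $\widetilde R$, regular over $\fX$, which is a power series ring over the completion of $\fY$ at the origin. Let $\widetilde M$ and $\widetilde\omega$ be the base changes of $M'$ and $\omega$. They have the following properties.

(P1) Their associated primes are minimal primes of $\widetilde R$, and $\widetilde\omega$ has generic ranks $\leq1$.

(P2) There is a perfect pairing $\widetilde M\times\widetilde M\to\widetilde\omega$ for which $\cA$, $e$ and the $e_k$ are self-adjoint.

(P3) At each generic point, $\widetilde M$ is a multiplicity free $H$-module. Its central character is given by $\Phi\exp z$, and its exponents satisfy Lemma \ref{special}(2).

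(P4) The support of $e\widetilde M$ contains $\fY_{\{0\}}$.

\subsection{raise the level}
For an orbit $O$, let $\fs(O)$ be the collection of strings of $(\Phi,N)$ for $N\in O$. In the inert case we group it into pairs $\Delta,\Delta^{-1}$ and pairwise distinct \emph{unpaired} strings. An unpaired string of length $d$ has centre $(-1)^{n-d}$. For $\zeta=\pm1$ write $[a,b]_\zeta=\{\zeta q^a,\zeta q^{a+1},\dots,\zeta q^b\}$. We consider three \emph{moves} on such collections. Each involves a distinguished string $\Delta$.

(I) Replace $\Delta$ and $\{v\}$ by their union, where $qv$ is the element of $\Delta$ of lowest position. In the inert case $\Delta$ and $\{v\}$ must belong to two different pairs, and their inverses are merged as well.

(II) ($l$ inert.) Replace a pair $\Delta=[-a,b]_\zeta$, $\Delta^{-1}$ by $[-b,b]_\zeta$ and $[-a,a]_\zeta$. Here $a,b\in\frac12\Z$ with $b>a\geq-\frac12$, and $\zeta=(-1)^{n-2b-1}$. There must be no unpaired $[-c,c]_\zeta$ with $a\leq c\leq b$. For $a=-\frac12$ the second string is empty.

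(III) ($l$ inert, $n$ odd.) Replace a pair $\Delta=[1,b]_1$, $\Delta^{-1}$ and the string $\{1\}$ by $[-b,b]_1$. Here $\{1\}$ must be the only unpaired string with centre $1$.

\begin{prop}\label{step}
Suppose that $\fY_O$ lies in the support of $e\widetilde M$, and that $\fs'$ is obtained from $\fs(O)$ by a move. Then this support contains a component $\fY_{O'}$ with $\fs(O')=\fs'$.
\end{prop}
\begin{proof}
\emph{Step 1: a divisor on $\fY_O$.} On $\fY_O^\circ$, the element $z$ runs over the Lie algebra of the centralizer of $(\Phi,N)$. Its reductive quotient is a product of general linear, orthogonal and symplectic algebras, acting on the multiplicity spaces of the strings. So the strings of $(\Phi\exp z,N)$ are those of $\fs(O)$ multiplied by factors $\exp(y_j)$, where the $y_j$ are coordinates on a Cartan subalgebra. In the split case there is one coordinate for each string. In the inert case there is one for each pair, and the unpaired strings do not move. The $y_j$ are defined up to a finite group of signed permutations. The map from $\fY_O^\circ$ to the quotient by this group is flat, surjective and homogeneous. Where the deformed strings are pairwise distinct, the group acts freely and the map is smooth.

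Put $y=y_\Delta-y_{\{v\}}$ for move (I), and $y=y_\Delta$ for the other moves. At the generic point of the hyperplane $y=0$ the deformed strings are distinct. A component of the preimage of this hyperplane is a cone, so it defines a height one prime $\fd$ of $\widetilde R$ lying on $\fY_O^\circ$. Complete at $\fd$, and extend the residue field so that the $y_j$ are defined. Then $\fY_O$ becomes the spectrum of a discrete valuation ring $A$ with \emph{uniformizer $y$}. At $\fd$, the strings involved in the move are still in the relative position required by the move, and there is no other relation among the $y_j$.

\emph{Step 2: the other components through $\fd$.} Let $\fY_{O'}\neq\fY_O$ contain $\fd$. Its generic strings specialize at $\fd$ to a collection $\mathfrak n$, which is stable under inversion if $l$ is inert. The ranks of the powers of $N$ between generalized eigenspaces can only drop under specialization. By the description of orbit closures in \cite{Zel}, $\mathfrak n$ arises from the strings at $\fd$ by repeatedly replacing two linked strings by their union and intersection. (Two strings are linked if their union is a string different from both.)

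At least one replacement occurs. Otherwise the two components would meet inside the preimage of a single $\fX_\mu^\circ$, which is regular. The only linked strings at $\fd$ are those involved in the move, and in each of the three cases the move is the only possible outcome. Specializing further to the origin gives $\fs(O')=\fs'$.

It remains to derive a contradiction from the assumption that, near $\fd$, the module $e\widetilde M$ is supported on $\fY_O$ alone.

\emph{Step 3: a second summand.} Let $k$ be the length of $\Delta$. Let $s$ be an $A$-valued exponent, with the given central character, whose first $k$ coordinates form the deformed string $\Delta$. Generically its stabilizer lies in $W_k$. The algebra $\cA^{W_k}\otimes_{\cA^W}\widetilde R_\fd^\wedge$ is finite over a complete local ring. Let $\iota$ be its idempotent attached to the reduction of $W_ks$. The generic exponents of $\iota\widetilde M$ are those whose first $k$ coordinates reduce at $\fd$ to the first $k$ coordinates of $s$, in some order.

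There are no such exponents on another component through $\fd$. Indeed, by Step 2 their positions would have sum $k/2$ for move (I). For the other moves the sum would be $k\theta$, where $\zeta q^\theta$ is the centre of $\Delta$. Since $\theta>0$, both contradict (P3).

On $\fY_O$, every such exponent lies in $W_ks$. For move (I) this holds because the elements of the deformed $\Delta$ are simple eigenvalues at $\fd$. For the other moves, suppose that $k_+$ of the first $k$ coordinates come from $\Delta$ and $k_-$ from $\Delta^{-1}$. The others come from unpaired strings. Comparing powers of $q$ at $\fd$ and using (P3), we get
\[k\theta=(k_+-k_-)\theta+(\text{sum of the positions})\leq(k_+-k_-)\theta.\]
So $k_+=k$, as claimed.

\emph{Step 4: $c_k(s)$ has valuation one.} Each linear factor in \eqref{cfun} which vanishes at $\fd$ is a unit times $y$. For move (I), the only one is the numerator $z_i-qv$ for the lowest element $z_i$ of $\Delta$. For move (III), the only one is $z_i-q$, again for the lowest element.

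For move (II), an unpaired string $[-c,c]_\zeta$ contributes $\prod_i(z_i-\zeta q^{c+1})/(z_i-\zeta q^{-c})$. This has valuation $1-1=0$ if $c<a$, and no factor vanishes if $c>b$. The remaining strings contribute units. So the valuation is that of the bracket. If $a$ and $b$ are integers, there are $a+1$ pairs $i<j$ in $[-a,b]$ with $i+j=1$, and $a$ pairs with $i+j=0$. Here $\zeta=-\eta$, so the last product is a unit. If $a$ and $b$ are not integers, both numbers of pairs equal $a+\frac12$. Here $\zeta=\eta$, and $\zeta q^{1/2}=\eta l$ lies in $\Delta$, so the last product has a simple zero. In all cases the valuation is one.

\emph{Step 5: parity.} Consider $M_1=e\widetilde M$ and $M_2=\iota e_k\widetilde M$, completed at $\fd$. By our assumption, Step 3 and (P1), both are free $A$-modules. By \eqref{rank} their ranks are at most one, and $M_1\neq0$. They are cut out by self-adjoint idempotents. So each has a perfect pairing with values in $\Hom(A,\widetilde\omega)$, which is isomorphic to $A$ by (P1).

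Let $m$ generate $M_1$, so that $(m,m)$ is a unit. Then $\iota m=\iota e_km$ lies in $M_2$. By Step 3, $\iota$ acts on the generic fibre as the projector for $W_ks$. So \eqref{mac} gives
\[(\iota m,\iota m)=(m,e\iota em)=C\,c_k(s)\,(m,m).\]
By Step 4 this has valuation one. But $M_2$ is a unimodular lattice of rank at most one, so $(m',m')$ is zero or has even valuation for every $m'\in M_2$. This is the contradiction.
\end{proof}

\begin{prop}\label{raise}
If $(\Phi_x,0)\in\fX_\lambda$, then the support of $e_\cV M$ contains a minimal prime of $R$ lying over $\fX_\lambda$.
\end{prop}
\begin{proof}
By (P4), Proposition \ref{step} and flatness, it is enough to reach the strings of $(\Phi,N_\lambda)$ by moves, starting from strings of length one. In the split case, build each string downwards from its highest element by moves (I).

In the inert case we first make a list of strings. Take one string from each pair of $(\Phi,N_\lambda)$. If $n$ is odd, let $[-b,b]_1$ be the shortest unpaired string of odd length, and take $[1,b]_1$ if $b>0$. Order the other unpaired strings by length, separately for odd and even lengths. The number of odd ones is even. Add an empty string to the even ones if their number is odd. Group each sequence into consecutive couples $[-a,a]_\zeta\subset[-b,b]_\zeta$, and take $[-a,b]_\zeta$ for each couple.

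The listed strings and their inverses, together with $\{1\}$ if $n$ is odd, partition the eigenvalues. Build them by moves (I). Then apply move (III) if it is needed, and finally one move (II) for each couple. The condition in (II) holds because the couples are consecutive.
\end{proof}

\section{Applications}\label{applications}

\subsection{intersection points on the eigenvariety}

\begin{proof}[Proof of Theorem A]
Suppose $(\Phi_x,0)\in\fX_\lambda$. By Proposition \ref{raise} and Lemma \ref{special}(1), $\cE(\cV)$ has a component through $x$ whose good points have type $\lambda$. These points are Zariski dense in it, so $x\in\cE(\cV)^\lambda$. Conversely, having $L$-parameter in $\fX_\lambda$ is a Zariski closed condition on the locus where $\rho$ is irreducible. It holds at a dense set of points of $\cE(\cV)^\lambda$, so it holds at $x$ if $x\in\cE(\cV)^\lambda$. The last assertion is Lemma \ref{shape}.
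\end{proof}

\begin{proof}[Proof of Theorem B]
At a point with Satake parameter $\{\alpha,1,\alpha^{-1}\}$ we have $T_l=l^2(\alpha+\alpha^{-1})+l-1$. On $\cE(\cV)^{new}$ we have $\alpha=l^{\pm2}$ at a dense set of points, and hence everywhere. So the condition is necessary.

Conversely, let $Z$ be an irreducible component of the zero locus of $T_l-l(l^3+1)$ in $\cE(\cU_0)$. The eigenvariety is equidimensional of dimension three, so $\dim Z\geq2$. By definition, a very Eisenstein point has central weight $\kappa_1=\kappa_2=\kappa_3$ \cite[\S4.4]{Zha}. The central weights form a curve, and the weight map has discrete fibres. So the points which are not very Eisenstein are Zariski dense in $Z$. They lie on $\cE(\cV)^{new}$ by \cite[Theorem 5.1]{Zha}. Since $\cE(\cV)^{new}$ is closed, it contains $Z$.
\end{proof}

The other degenerate value $T_l=-(l^3+1)$ corresponds to $\alpha=-l^{\pm1}$, which has shape $(2,1)$. The components which Theorem A produces there come from the other maximal compact subgroup at $l$. They are old in the terminology of \cite{Zha}, but they are not components of $\cE(\cU_0)$.

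\subsection{construction of such points and further development}

\begin{prop}\label{exist}
Let $n\geq3$ be odd. There is a level $\cU_0$ with the following property, for a positive density of split primes $l$ and a positive density of inert primes $l$. The space $\cE(\cU_0)$ has a point which satisfies the hypothesis of Theorem A, and whose Satake parameter at $l$ is the string of length $n$ with centre $1$. In particular $\cE(\cU_0)$ meets $\cE(\cV)^{(n)}$. If $l$ is split, this point lies on $\cE(\cV)^\lambda$ for every $\lambda$.
\end{prop}
\begin{proof}
We use symmetric powers, as proposed for $n=3$ in \cite[\S5.2]{Zha}. Take an elliptic curve over $\Q$ without complex multiplication, with good ordinary reduction at $p$ and good reduction at the primes ramified in $E$. Its Hida family gives a representation $\rho_B:G_\Q\to GL_2(\cO(B))$ over a small closed disc $B$ of weights $k$ around $2$. Inertia at $p$ acts with diagonal characters $\varepsilon^{k-1}$ and $1$. Put
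\[\rho'=\mathrm{Sym}^{n-1}\rho_B\otimes(\varepsilon\det\rho_B)^{(1-n)/2}.\]
By Serre's open image theorem, $\rho'$ is irreducible on $G_{E(\mu_{p^\infty})}$ at $k=2$. After shrinking $B$, this holds at all its points.

For integers $k>2$ in $B$, the representation $\rho'_k$ is automorphic \cite{NTsym}. Its base change to $E$ is cuspidal, and descends to $G$ because $n$ is odd \cite{KMSW}. The local parameters at the bad primes lie in finitely many inertial classes, so one level $\cU_0$ serves for all $k$. The eigenvariety is closed in the space of pairs formed by a pseudocharacter and a character $\delta$, and these $k$ are Zariski dense in $B$. So $\rho'|_{G_E}$, with its ordinary refinement, defines a map $B\to\cE(\cU_0)$.

For $\sigma\in G_\Q$ put
\[f_\sigma=\varepsilon(\sigma)(\tr\rho_B(\sigma))^2-(1+\varepsilon(\sigma))^2\det\rho_B(\sigma)\in\cO(B).\]
Take $\sigma$ in the inertia group at $p$ with $\varepsilon(\sigma)=1+p$. Then
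\[f_\sigma=\big((1+p)^k-1\big)\big((1+p)^{k-1}-(1+p)\big)\]
is nonzero and vanishes at $k=2$. By Weierstrass preparation, $f_{\sigma'}$ has a zero on $B$ for all $\sigma'$ near $\sigma$. The field cut out by $\rho_B$ and $\varepsilon$ is unramified at the primes ramified in $E$, so it does not contain $E$. By Chebotarev's theorem, $f_{\mathrm{Frob}_l}$ therefore has a zero for a positive density of split $l$ and of inert $l$. At such a zero, the eigenvalues of $\rho_B(\mathrm{Frob}_l)$ have ratio $l^{\pm1}$. So $\rho'$ has the stated Satake parameter. Its entries are distinct, and Theorem A applies.
\end{proof}

Since $\cE(\cV)^\lambda$ is closed, it also contains the Zariski closure of the points supplied by Theorem A, whether or not $\rho$ is irreducible there. Other reducible points are outside our method, because Lemma \ref{sigma} needs irreducibility. The parity argument also only increases the monodromy, so it says nothing about level lowering.

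\end{document}
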